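\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{Real numbers with an optimal transcendence measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are real numbers $\xi$ such that $|P(\xi)|\ge(CH)^{-n}$ for all $n,H\ge1$ and every non-zero integer polynomial $P$ of degree at most $n$ and height at most $H$, where $C$ depends on $\xi$ alone. By the box principle, only the value of $C$ can be improved. These numbers form a set of full Hausdorff dimension, and almost every real number satisfies the same inequality up to a fixed power of $\log H$.
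\end{abstract}

\maketitle

\section{Introduction}

Let $\cP_n$ be the set of integer polynomials of degree at most $n$, and let the height $H(P)$ be the largest modulus of a coefficient of $P$. A {\sl transcendence measure\/} for $\xi\in\RR$ is a lower bound for
$$\Omega_\xi(n,H):=\min\{|P(\xi)|:0\ne P\in\cP_n,\ H(P)\le H\},\qquad n,H\in\NN.$$
Dirichlet's box principle limits how good such a bound can be: for every $\xi$,
\begin{equation}\label{E:box}
\Omega_\xi(n,H)\le(1+|\xi|)^nH^{-n}.
\end{equation}
This paper is about whether that limit is attained. Denote by $\cE$ the set of $\xi\in\RR$ for which there is $C=C(\xi)$ with
\begin{equation}\label{E:opt}
\Omega_\xi(n,H)\ge(CH)^{-n}\qquad\text{for all }n,H\in\NN.
\end{equation}

For a fixed degree the situation is well understood. Sprind\v zuk \cite{Sp} proved Mahler's conjecture that $\Omega_\xi(n,H)\ge c(\xi,n,\varepsilon)H^{-n-\varepsilon}$ for almost all $\xi$, and Bernik \cite{Ber} replaced $H^{-\varepsilon}$ by $(\log 2H)^{-1-\varepsilon}$. The set
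$$\cB_n:=\Big\{\xi\in\RR:\inf_H H^n\,\Omega_\xi(n,H)>0\Big\}$$
is Lebesgue null. Bugeaud asked whether it contains transcendental numbers \cite[\S10.2]{Bu1}, and then about all degrees at once \cite[Problem 2.9.11]{Bu2}. Beresnevich \cite{Be} showed that finite intersections of the sets $\cB_n$ are {\sl thick}, meaning that they meet every open interval in a set of Hausdorff dimension one. Beresnevich, Nesharim and Yang \cite{BNY} proved that each $\cB_n$ is absolute winning, so that $\bigcap_n\cB_n$ is thick; see also \cite{Ya,DS}. These results do not control the constants as $n$ grows. The proofs in \cite{Be,BNY} use quantitative non-divergence in the space of lattices \cite{KM}, whose constants and exponents deteriorate with the dimension.

When both $n$ and $H$ vary, the known results are metric. Nesterenko \cite{Ne} obtained $\log\Omega_\xi(n,H)\ge-c(\xi)(n+\log H)^2$ for almost all $\xi$. Work on Sprind\v zuk's classification by Chudnovsky, Amoroso, Amou and Bugeaud led to bounds of the shape $\Omega_\xi(n,H)\ge c(\xi)(nH)^{-An}$ with a constant $A>1$; see \cite[Chapter 8]{Bu1} and \cite{AB}. Such bounds differ from \eqref{E:box} both in the exponent of $H$ and by a power of $n^n$. To our knowledge it has remained open whether $\cE$ is non-empty, which is the form of Bugeaud's problem that is uniform in the degree. We settle this question.

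\begin{theorem}\label{T:main}
The set $\cE$ is thick. In particular, there are real numbers $\xi$ such that
$$\log\Omega_\xi(n,H)=-n\log H+O(n)$$
uniformly for all $n,H\in\NN$.
\end{theorem}

Theorem \ref{T:main} is the case $S=\RR$ of a more precise statement.

\begin{theorem}\label{T:win}
For every absolute winning set $S\subset\RR$, the set $\cE\cap S$ is thick.
\end{theorem}

The same argument gives a metric result. Some logarithmic factor is necessary in it, already for $n=1$.

\begin{theorem}\label{T:ae}
For almost every $\xi\in\RR$ there is $C=C(\xi)$ such that
$$\Omega_\xi(n,H)\ge(CH)^{-n}(\log 4H)^{-2400}\qquad\text{for all }n,H\in\NN.$$
\end{theorem}

The main step is a substitute for non-divergence that is uniform in $n$ (Proposition \ref{P:transfer}). We count the polynomials that are small on a disc by a Gaussian sum, and transfer bounds for this count from large discs to small ones. This rests on a correlation inequality of Regev and Stephens-Davidowitz \cite{RS}. We use it in the way submodularity is used for subcritical projection and multislicing estimates by B\'enard and He \cite{BH}, B\'enard, He and Zhang \cite{BHZ}, and Lin \cite{Li}. The remaining loss is removed by an induction on scales. Keeping track of the size of $P'(\xi)$ in such an induction is an idea taken from \cite{Be,Ya,BNY}.

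In \S\ref{S:2} we collect what we need about games and Gaussian sums. In \S\ref{S:3} we state a local result, Theorem \ref{T:local}, and deduce it from two lemmas, which are proved in \S\ref{S:4} and \S\ref{S:5}. Theorems \ref{T:win} and \ref{T:ae} are proved in \S\ref{S:6}, and \S\ref{S:7} contains consequences and questions.

\section{Preliminaries on games and Gaussian sums}\label{S:2}

All logarithms are to base $2$, and $y_+=\max\{y,0\}$. We fix a closed dyadic interval $J\subset(0,1)$ and $\delta>0$ with $J\subset[2\delta,1-2\delta]$, and put
$$\gamma=0.99,\qquad\eta=10^{-5},\qquad n_0=\eta^{-2}.$$
Implied constants depend only on $J$. The integer $\sigma_0$ is always assumed large in terms of $J$. The notation $o(\cdot)$ refers to $\sigma_0\to\infty$ and is uniform in all other parameters.

\subsection{The absolute game}
Let $0<\beta<1/3$. In McMullen's game \cite{Mc}, Bob starts with a compact interval $I_0$. Given $I_i$, Alice deletes an interval of length at most $\beta|I_i|$, and Bob picks a closed interval $I_{i+1}$ of length at least $\beta|I_i|$ in what is left of $I_i$. A set $S$ is {\sl absolute winning\/} if for every $\beta$ Alice can force $\bigcap I_i$ to meet $S$. This property is preserved by countable intersections and by bi-Lipschitz homeomorphisms of $\RR$ \cite{Mc}. We use the following result only for the finitely many degrees $n<n_0$.

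\begin{theorem}[{\cite[Theorem 1.1 and \S1.2]{BNY}}]\label{T:BNY}
Every $\cB_n$ is absolute winning.
\end{theorem}

\subsection{Deletion schemes}
A {\sl cell of level\/} $\ell$ is a closed dyadic interval $I\subset J$ of length $2^{-\ell}$. Its left endpoint is denoted by $x_I$. A {\sl scheme\/} attaches to each cell $I$ a countable family $\cU(I)$ of closed intervals of positive length. It {\sl removes\/} the union of the sets $I\cap U$, over all cells $I$ and all $U\in\cU(I)$. Its {\sl cost\/} is
$$\sup_I\sum_{U\in\cU(I)}(|U|/|I|)^\gamma.$$
The cost of a countable union of schemes is at most the sum of their costs. A scheme is a positional strategy in the potential game of \cite{FSU}, and the next lemma is a version of the dimension estimates in \cite{BV,BFS}.

\begin{lemma}\label{L:cantor}
Let $S$ be absolute winning and let $h\ge400$ be an integer. If $X$ is removed by a scheme of cost at most $2^{-3h}$, then $\dim\big((S\cap J)\smallsetminus X\big)\ge1-1/h$.
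\end{lemma}

\begin{proof}
Let $\Phi(I)$ be the sum of $(|U|/|I|)^\gamma$ over the intervals $U$ that meet $I$ and are attached to cells containing $I$. Call $I$ good if $\Phi(I)\le2^{-\gamma h}$. Then $J$ is good.

Split a good cell $I$ into $2^h$ equal cells $I'$. An interval counted in $\Phi(I)$ has length at most $|I'|$, so it meets at most three of them. Such intervals contribute at most $3\cdot2^{\gamma h}\Phi(I)\le3$ to $\sum\Phi(I')$. Those attached to cells strictly inside $I$ contribute at most $2^h\cdot h\cdot2^{\gamma h-3h}\le1$. Hence at most $4\cdot2^{\gamma h}$ of the cells $I'$ are not good. Alice's strategy for $S$ with $\beta=2^{-h}$ rules out at most three more, so at least $2^{h-1}$ remain.

Iterating, we obtain a Cantor subset of $S$ of dimension at least $1-1/h$. An irrational point of it cannot lie in $X$, since $\Phi$ would then be unbounded on the cells containing that point.
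\end{proof}

Call a scheme depending on $\sigma_0$ {\sl small\/} if its cost and the measure of the removed set are both $o(1)$. In a scheme of cost $\varepsilon\le1$, the intervals attached to the cells of one level remove a set of measure at most $\varepsilon$. This gives a criterion:
\begin{equation}\label{E:small}
\parbox{0.82\textwidth}{a union of schemes is small if the $i$-th one has cost $O(N_i^{-4})$ and uses only levels $O(N_i^2)$, where $\sum_iN_i^{-2}=o(1)$.}
\end{equation}

\subsection{Gaussian sums}
For a positive definite quadratic form $Q$ on $\RR^{n+1}$ let $Q^*$ be the dual form and let $\theta(Q)=\sum_{p\in\ZZ^{n+1}}e^{-\pi Q(p)}$. Write $\EE_Q$ for the expectation with respect to the weights $e^{-\pi Q(p)}/\theta(Q)$. Parts (i)--(iii) below are standard \cite{Ba}, and (iv) follows from \cite{RS}. We include the short proofs.

\begin{lemma}\label{L:gauss}
Let $A,A'$ be positive semidefinite forms.
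\begin{itemize}
\item[(i)] $\theta(Q)=(\det Q)^{-1/2}\theta(Q^*)$, and
$1\le\dfrac{\theta(Q)}{\theta(Q+A)}\le\Big(\dfrac{\det(Q+A)}{\det Q}\Big)^{1/2}$.
\item[(ii)] If $\phi$ is a linear form with $\phi^2\le Q$, then $\EE_Q\phi^2\le1/(2\pi)$.
\item[(iii)] $e^{-\pi u}\#\{p:Q(p)\le u\}\le\theta(Q)\le2\#\{p:Q(p)\le n+1\}$ for all $u\ge0$.
\item[(iv)] $\theta(Q+A)\,\theta(Q+A')\le\theta(Q)\,\theta(Q+A+A')$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Poisson summation together with $(Q+A)^*\le Q^*$. It gives $\theta(Q+\varepsilon\phi^2)\ge(1+\varepsilon)^{-1/2}\theta(Q)$, and (ii) follows on letting $\varepsilon\to0$. By (ii) we have $\EE_QQ\le(n+1)/(2\pi)$, so Markov's inequality gives the upper bound in (iii). The lower bound is trivial.

The functions $e^{-\pi A(p)}$ and $e^{-\pi A'(p)}$ are averages of functions $\cos(u\cdot p)$. For (iv) it therefore suffices to show that $\cos(u\cdot p)$ and $\cos(u'\cdot p)$ have non-negative covariance. If $p,p'$ are independent samples, the covariance equals $2\EE\big[g(p+p')g(p-p')\big]$ with $g(y)=\sin(u\cdot y/2)\sin(u'\cdot y/2)$. The pair $(p+p',p-p')$ runs over all pairs of integer vectors congruent modulo $2$, and $2Q(p)+2Q(p')=Q(p+p')+Q(p-p')$. So the covariance is a positive multiple of a sum of squares, one for each class modulo $2$.
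\end{proof}

\section{A local form of the main theorems}\label{S:3}

All three theorems will follow from the next one.

\begin{theorem}\label{T:local}
There is a set $X$, removed by a small scheme, with the following property. For all integers $n\ge n_0$ and $r\ge\sigma_0$ there is a scheme $\cU_{n,r}$ of cost at most $2^{-nr/300}$ such that, whenever $\xi\in J\smallsetminus X$ and $\Omega_\xi(n,H)<(4^rH)^{-n}$, the point $\xi$ is removed by $\cU_{n,r}$ through a cell of level at most $2n(r+\lceil\log H\rceil)$.
\end{theorem}

We identify $P=\sum c_jz^j$ with its coefficient vector, whose Euclidean norm is $\|P\|$. Put $P^{[j]}=P^{(j)}/j!$, and let $|P|_{x,\ell}$ be the maximum of $|P(z)|$ on the complex disc $|z-x|\le2^{-\ell}$. By Cauchy's inequality,
\begin{equation}\label{E:cauchy}
|P^{[j]}(x)|\le\delta^{-j-1}\|P\|\qquad(x\in J).
\end{equation}
Given integers $n\ge1$ and $\sigma\ge\sigma_0$, we always write
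$$N=n\sigma,\qquad\nu=\sqrt{n+1},\qquad T=\lfloor N/10\rfloor,\qquad a_0=N-0.99\,T.$$
For $x\in J$, $\ell>0$ and $t\ge0$ define quadratic forms on polynomials of degree at most $n$ by
$$Q_0(P)=4^{-\sigma}\|P\|^2,\qquad B_{x,\ell,t}(P)=4^{-\sigma}\sum_{0\le j<t/\ell}4^{t-j\ell}P^{[j]}(x)^2,$$
and set
$$F(x,\ell,t)=\log\theta(Q_0+B_{x,\ell,t}),\qquad v(\ell,t)=\sum_{j\ge0}(t-j\ell)_+.$$
Thus $2^F$ is a smoothed count of the polynomials of height about $2^\sigma$ that have size about $2^{\sigma-t}$ on a disc of radius $2^{-\ell}$. It is non-decreasing in $\ell$ and non-increasing in $t$. Our first key lemma says that $F$ is not much larger than the value $(N-v)_+$ suggested by volume. Let
$$\ell_*=\ell_*(n,\sigma)=\begin{cases}n/\sqrt\sigma&\text{if }\sigma\le(\log n)^3,\\ \eta^2N&\text{if }\sigma>(\log n)^3.\end{cases}$$

\begin{lemma}\label{L:count}
For $\xi\in J$ outside the set removed by a small scheme, the following hold for all $n\ge n_0$ and $\sigma\ge\sigma_0$.
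\begin{itemize}
\item[(i)] If $\ell_*\le\ell\le2N$ and $0\le t\le2N$, then
$F(\xi,\ell,t)\le\big((1+5\eta)N-v(\ell,t)\big)_++o(\ell_*)$.
\item[(ii)] If $0\ne P\in\cP_n$ and $H(P)\le2^\sigma$, then $|P|_{\xi,\ell_*}\ge2^{-N/2}$.
\end{itemize}
\end{lemma}

For the second lemma we need two families of convex bodies in $\RR^{n+1}$. Let $K(x;a,b,\sigma)$ be defined by
$$|P(x)|\le\nu2^{-a},\qquad|P'(x)|\le\nu2^{\sigma-b},\qquad\|(c_j)_{j\ge2}\|\le\nu2^\sigma.$$
For $y=(y_0,\dots,y_n)$ put $y_1(x)=y_1-xy_0$ and $y_j(x)=y_j-x^jy_0-jx^{j-1}y_1(x)$ for $j\ge2$. Then
$\sum_jy_jc_j=y_0P(x)+y_1(x)P'(x)+\sum_{j\ge2}y_j(x)c_j$.
Let $K^*(x;a,b,\sigma)$ be defined by
$$|y_0|\le\nu2^a,\qquad|y_1(x)|\le\nu2^{b-\sigma},\qquad\|(y_j(x))_{j\ge2}\|\le\nu2^{-\sigma}.$$
Denote by $Z$ and $Z^*$ the numbers of integer points in $K$ and $K^*$.

The form $q=4^aP(x)^2+4^{b-\sigma}P'(x)^2+4^{-\sigma}\sum_{j\ge2}c_j^2$ has determinant $4^{a+b-N}$. The body $K$ lies between $\{q\le n+1\}$ and $\{q\le3(n+1)\}$, and likewise for $K^*$ and $q^*$. By Lemma \ref{L:gauss}(i),(iii), dilating either body by a bounded factor greater than one changes the logarithm of its number of integer points by $O(n)$, and
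\begin{equation}\label{E:dual}
\log Z(x;a,b,\sigma)=\log Z^*(x;a,b,\sigma)+N-a-b+O(n).
\end{equation}
Now let $t=a+\sigma$ and $\ell=t-b$, with $0\le b\le t/2$. Every $P\in K$ has $\|P\|=O(\nu2^\sigma)$ and $B_{x,\ell,t}(P)\le2\nu^2$. Therefore
\begin{equation}\label{E:ZF}
\log Z(x;a,b,\sigma)\le F(x,\ell,t)+O(n),\qquad\text{where }v(\ell,t)=a+b+\sigma.
\end{equation}

\begin{lemma}\label{L:excl}
For $\xi\in J$ outside the set removed by a small scheme, the following hold for all $n\ge n_0$ and $\sigma\ge\sigma_0$.
\begin{itemize}
\item[(i)] $K(\xi;a_0,T,\sigma)$ contains no non-zero $P\in\cP_n$ with $H(P)\le2^{(1+\eta)\sigma}$.
\item[(ii)] $\log Z(\xi;a_0,T,\sigma)=O(n)$.
\end{itemize}
\end{lemma}

We defer the proofs of both lemmas and first derive the theorem from them.

\begin{proof}[Proof of Theorem \ref{T:local}]
Let $X$ be the union of the sets excluded in Lemmas \ref{L:count} and \ref{L:excl}. Fix $n$ and $r$. For integers $b\ge0$ and $\sigma\ge r$ put
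$$M(b)=\Big\lceil\frac{b+nr}{100}\Big\rceil,\qquad a_\sigma(b)=N-b+M(b).$$
Note that $a_\sigma$ is non-increasing, that $a_\sigma(T)\ge a_0$, and that $n=o(M(b))$. We consider two kinds of integer triples $(a,b,\sigma)$ with $\sigma\ge r$.
\begin{itemize}
\item A {\sl primal triple\/} has $0\le b<T$ and $a=a_\sigma(b)$. A {\sl witness\/} for it at $x$ is an integer point of $K(x;a,b,\sigma)$ with $|P'(x)|>\nu2^{\sigma-b-1}$.
\item A {\sl dual triple\/} has $0\le b\le N/40$ and $0\le N-a-b-M(b)<n$. A witness for it at $x$ is an integer point of $K^*(x;a,b,\sigma)$ with $|y_0|>\nu2^{a-1}$.
\end{itemize}
The {\sl scale\/} of a triple is $\ell=a+\sigma-b$. We write $M=M(b)$ and $R=4M$. Then $M\le0.012N$ and $\ell-b-R\ge N/2$, and for a dual triple $b+R<T$.

The following observation will be used twice. Suppose that $0\le b\le T$, $a\ge a_\sigma(b)$, and $P$ is an integer point of $K(x;a,b,\sigma)$. Then
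\begin{equation}\label{E:alt}
\parbox{0.82\textwidth}{either $P\in K(x;a_0,T,\sigma)$, or $P$ is a witness at $x$ for a primal triple of scale at most $a_\sigma(b)+\sigma-b$.}
\end{equation}
To see this, take the largest integer $b'\in[b,T]$ with $|P'(x)|\le\nu2^{\sigma-b'}$ and use $a\ge a_\sigma(b')$.

\medskip
\textbf{Step 1: the scheme.} Fix a triple and a cell $I$ of level $\ell-R$, so that $|I|=2^{R+b-a-\sigma}$. Let $\cW(I)$ be the set of all witnesses for the triple at points of $I$.

Suppose the triple is primal and $P\in\cW(I)$. Since $P''=O(\nu2^\sigma)$ on $J$, the derivative $P'$ varies by $o(\nu2^{\sigma-b})$ on $I$. Hence $\nu2^{\sigma-b-2}\le|P'|\le\nu2^{\sigma-b+1}$ on $I$, and
\begin{equation}\label{E:W1}
\cW(I)\subset3K(x;a-R,b,\sigma)\qquad\text{for every }x\in I.
\end{equation}
Suppose the triple is dual and $y\in\cW(I)$. Then $|y_1(x)|\le2\nu2^{b+R-\sigma}$ on $I$. As $y_j'(x)=-j(j-1)x^{j-2}y_1(x)$, the vector $(y_j(x))_{j\ge2}$ varies on $I$ by $O(\nu2^{b+2R-\sigma-\ell})=o(\nu2^{-\sigma})$. Hence
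\begin{equation}\label{E:W2}
\cW(I)\subset2K^*(x;a,b+R,\sigma)\qquad\text{for every }x\in I.
\end{equation}

In both cases the points of $I$ at which a given element of $\cW(I)$ is a witness lie in an interval of length $8\cdot2^{-\ell}=8\cdot2^{-4M}|I|$. This follows from the lower bound for $|P'|$, respectively $|y_0|$. If $\#\cW(I)\le2^{3.5M}$, we attach these intervals to $I$. Otherwise we attach nothing for this triple. Doing so for all triples defines $\cU_{n,r}$.

Given $M$, there are $O(1)$ possible values of $b$ and $O(n)$ possible values of $a-N$. The level $\ell-R$ then determines $\sigma$. So the cost is at most
$$\sum_{M\ge nr/100}O(n)\,2^{(3.5-4\gamma)M}\le2^{-nr/300}.$$

\medskip
\textbf{Step 2: a minimal triple.} Let $\xi\in J\smallsetminus X$, and let $0\ne P\in\cP_n$ satisfy $H(P)\le H$ and $|P(\xi)|<(4^rH)^{-n}$. With $\sigma=r+\lceil\log H\rceil$ we have $P\in K(\xi;a_\sigma(0),0,\sigma)$. By \eqref{E:alt} and Lemma \ref{L:excl}(i), some triple of scale at most $2n(r+\lceil\log H\rceil)$ has a witness at $\xi$.

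Changing notation, let $(a,b,\sigma)$ be a triple of least scale $\ell$ that has a witness at $\xi$, and let $I\ni\xi$ be a cell of level $\ell-R$. It suffices to show that $\log\#\cW(I)\le3.5M$.

\medskip
\textbf{Case (1).} The triple is dual. By \eqref{E:W2} and \eqref{E:dual},
$$\log\#\cW(I)\le\log Z(\xi;a,b+R,\sigma)+3M+O(n).$$
We have $a_\sigma(b+R)\le N-b-2M\le a$. By \eqref{E:alt} and the minimality of $\ell$, all integer points of $K(\xi;a,b+R,\sigma)$ lie in $K(\xi;a_0,T,\sigma)$. Lemma \ref{L:excl}(ii) gives $\log\#\cW(I)\le3M+O(n)\le3.5M$.

\medskip
\textbf{Case (2).} The triple is primal. By \eqref{E:W1} and \eqref{E:dual},
$$\log\#\cW(I)\le\log Z^*(\xi;a-R,b,\sigma)+3M+O(n).$$
Let $\sigma_1=\min\{\sigma,\max\{r,\lceil40b/n\rceil\}\}$. Then $b\le n\sigma_1/10$ and $n\sigma_1\le4000M$. We claim that every integer point $y$ of $K^*(\xi;a-R,b,\sigma)$ lies in $K^*(\xi;n\sigma_1-b,b,\sigma_1)$.

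Lowering $\sigma$ relaxes the last two conditions defining $K^*$. So if the claim fails for $y$, then the least integer $a'$ with $|y_0|\le\nu2^{a'}$ satisfies
$$n\sigma_1-b<a'\le a-R=N-b-3M.$$
Put $\sigma'=\lceil(a'+b+M)/n\rceil$. Then $\sigma_1<\sigma'\le\sigma$, which forces $\sigma'\ge r$ and $b\le n\sigma'/40$. Thus $y$ is a witness at $\xi$ for the dual triple $(a',b,\sigma')$, whose scale is less than $\ell$. This contradiction proves the claim.

By \eqref{E:dual}, \eqref{E:ZF} and Lemma \ref{L:count}(i),
$$\log Z^*(\xi;n\sigma_1-b,b,\sigma_1)\le6\eta n\sigma_1+O(n)\le0.24M+O(n).$$
Hence $\log\#\cW(I)\le3.5M$ in this case too.
\end{proof}

\section{Proof of Lemma \ref{L:count}}\label{S:4}

We will bound $F$ at one scale and carry the bound to finer scales by the following inequality.

\begin{prop}\label{P:transfer}
For $\xi\in J$ outside the set removed by a small scheme, and for all $n\ge1$ and $\sigma\ge\sigma_0$,
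$$F(\xi,\ell',t')\le F(\xi,\ell,t)+\big(v(\ell,t)-v(\ell',t')\big)_++N^{0.9}$$
whenever $N(\log N)^{-7}\le\ell\le\ell'\le N\log N$ and $0\le t,t'\le N\log N$.
\end{prop}

\subsection{A lower bound for Wronskians}

\begin{lemma}\label{L:wr}
Let $1\le e<d$, let $p_1,\dots,p_e$ be real polynomials of degree less than $d$ with orthonormal coefficient vectors, and let $D(w)=\det\big(p_i^{[j]}(w)\big)_{1\le i\le e,\,0\le j<e}$. Then $D\ne0$ and $\deg D\le d^2$. If $0<\varepsilon\le1$ and $w\in[0,1]$ is at distance at least $\varepsilon$ from all zeros of $D$, then $|D(w)|\ge\varepsilon^{d^2}2^{-O(d^6)}$.
\end{lemma}

\begin{proof}
For an $e$-element set $S\subset\{0,\dots,d-1\}$, let $\omega_S$ be the corresponding minor of the coefficient matrix and $\Sigma(S)$ the sum of the elements of $S$. Then $\sum\omega_S^2=1$. Put $\Lambda=2^{4d^2}$. The convex function $y\mapsto\max_S\log(|\omega_S|\Lambda^{y\Sigma(S)})$ has at most $d^2$ linear pieces. So a single $S$ attains the maximum throughout some interval $[y-1,y+1]\subset[0,2d^2]$. Let $\rho=\Lambda^y$.

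The polynomials $p_i(\rho w)$ have minors $\omega_{S'}\rho^{\Sigma(S')}$. Those with $\Sigma(S')\ne\Sigma(S)$ are smaller in modulus than the one for $S$ by a factor of at least $\Lambda$. By Cramer's rule the span of these polynomials has a basis $w^i+\sum_{l\notin S}b_{il}w^l$, $i\in S$, with $|b_{il}|\le\Lambda^{-1}$. The matrix of divided derivatives of this basis at $w=1$ differs from $\big(\binom ij\big)_{i\in S,\,j<e}$ by at most $2^d/\Lambda$ in each entry. The latter matrix has a non-zero integer determinant (a Vandermonde determinant divided by factorials), and the two determinants differ by at most $2^{3d^2}/\Lambda\le1/2$. Therefore
$$\rho^{\binom e2}|D(\rho)|\ge\tfrac12|\omega_S|\rho^{\Sigma(S)}\ge2^{-d-1}\rho^{\binom e2}.$$
Finally, $1\le\rho\le2^{8d^4}$, and $|w-\zeta|/|\rho-\zeta|\ge\varepsilon/(2\rho)$ for each of the at most $d^2$ zeros $\zeta$ of $D$.
\end{proof}

\subsection{Proof of Proposition \ref{P:transfer}}
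Fix $n,\sigma$, and put $s=\lceil N^{2/3}\rceil$ and $k=\lceil3(\log N)^8\rceil$. We only use scales $\ell\ge\frac12N(\log N)^{-7}$, so each form $B_{x,\ell,t}$ below has at most $k$ terms. Write $\tO(Y)$ for $O(Y(\log N)^{O(1)})$. For positive semidefinite forms put $f(A)=\log\theta(Q_0+A)$, and write $A\preceq A'$ if $A\le2^{\tO(1)}(Q_0+A')$. Comparing $f(A)$ and $f(A')$ with $f(A+A')$ by Lemma \ref{L:gauss}(i), we get
\begin{equation}\label{E:rank}
A\preceq A',\quad\operatorname{rank}A\le k\qquad\Longrightarrow\qquad f(A')\le f(A)+\tO(1).
\end{equation}

\medskip
\textbf{Step 1: comparisons at one scale.} Let $x$ and $x'=x+2^{-\ell}w$ lie in $J$, with $|w|\le1$, and let $d\le k$. Define vectors in $\RR^d$ by
$$\pi(P)=\big(2^{-i\ell}P^{[i]}(x)\big)_{0\le i<d},\qquad\lambda_j=\Big(\tbinom ijw^{i-j}\Big)_{0\le i<d}.$$
Taylor's formula and \eqref{E:cauchy} give
\begin{equation}\label{E:taylor}
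\big|2^{-j\ell}P^{[j]}(x')-\lambda_j\cdot\pi(P)\big|\le2^{\tO(1)-d\ell}\|P\|\qquad(0\le j<d).
\end{equation}
With $d=\lceil t/\ell\rceil$ this shows that $B_{x',\ell,t}\preceq B_{x,\ell,t}$. By symmetry,
\begin{equation}\label{E:move}
F(x',\ell,t)=F(x,\ell,t)+\tO(1).
\end{equation}
We also have
\begin{equation}\label{E:lip}
F(x,\ell,t')\le F(x,\ell,t)+\big(v(\ell,t)-v(\ell,t')\big)_++\tO(1).
\end{equation}
This is clear for $t'\ge t$. For $t'<t$, the form $A=4^{-\sigma}\sum_{j<t/\ell}4^{(t'-j\ell)_+}P^{[j]}(x)^2$ satisfies $A\preceq B_{x,\ell,t'}$ by \eqref{E:cauchy}. Raise its coefficients one at a time to those of $B_{x,\ell,t}$. Each change multiplies $\det(Q_0+A)$ by at most the ratio of the two coefficients, so \eqref{E:lip} follows from \eqref{E:rank} and Lemma \ref{L:gauss}(i).

\medskip
\textbf{Step 2: the scheme.} Let $\ell,\tau\le N\log N$ be multiples of $s$, with $\tau\ge0$. Let $I$ be a cell of level $\ell$, and take $x=x_I$ and $d=d_\tau=\lfloor\tau/\ell\rfloor+1$. Abbreviate $B_\tau=B_{x,\ell,\tau}$. For a subspace $V\subset\RR^d$ with orthogonal projection $\operatorname{pr}_V$, set
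$$A_V(P)=4^{\tau+s-\sigma}\|\operatorname{pr}_V\pi(P)\|^2,\qquad g(V)=f(B_\tau)-f(B_\tau+A_V),$$
$$g_0(V)=g(V)-\frac{\dim V}{d}\,g(\RR^d).$$
Note that $A_{\RR^d}=B_{\tau+s}$ and $g_0(0)=g_0(\RR^d)=0$. By compactness there is a subspace $U$ minimizing $g_0$.

For each $1\le e<d$ choose a subspace $U_e$ of dimension $d-e$ that contains $U$ or is contained in $U$. Let $D$ be the polynomial of Lemma \ref{L:wr} for an orthonormal basis of $U_e^\perp$. For every zero $\zeta$ of $D$, attach to $I$ the interval of length $2N^{-6}|I|$ centred at $x+2^{-\ell}\operatorname{Re}\zeta$. For given $n,\sigma$ at most $N$ intervals are attached to any cell. By \eqref{E:small}, the union over all $n\ge1$ and $\sigma\ge\sigma_0$ is a small scheme.

Let $\xi=x+2^{-\ell}w\in I$ be a point that is not removed, let $1\le e\le d$, and let $V$ be the span of $\lambda_0,\dots,\lambda_{e-1}$. We claim that
\begin{equation}\label{E:share}
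g(V)\ge\frac ed\big(f(B_\tau)-f(B_{\tau+s})\big)-\tO(1).
\end{equation}
Since $g(\RR^d)\ge f(B_\tau)-f(B_{\tau+s})$, it is enough to prove $g_0(V)\ge-\tO(1)$, and we may assume $e<d$.

The matrix formed by $\lambda_0,\dots,\lambda_{e-1}$ and an orthonormal basis of $U_e$ has entries at most $2^d$ and determinant $\pm D(w)$. By Lemma \ref{L:wr} its inverse has norm at most $2^{\tO(1)}$. It follows that $U\cap V=0$ or $U+V=\RR^d$. It also follows that every unit vector of $U+V$ is a sum of vectors of $U$ and $V$ of length at most $2^{\tO(1)}$, whence $A_{U+V}\preceq A_U+A_V$. Apply Lemma \ref{L:gauss}(iv) with $Q=Q_0+B_\tau+A_{U\cap V}$ and the semidefinite forms $A_U-A_{U\cap V}$ and $A_V-A_{U\cap V}$. Together with \eqref{E:rank} this gives
$$g_0(U)+g_0(V)\ge g_0(U\cap V)+g_0(U+V)-\tO(1).$$
One of the two terms on the right is zero, and the other is at least $g_0(U)$. This proves \eqref{E:share}.

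\medskip
\textbf{Step 3: from scale $\ell$ to scale $\ell+s$.} Let $t\le N\log N$ be a multiple of $s$, and let $\tau$ run over $0,s,\dots,t-s$. Put $e_\tau=\min\{d_\tau,(t-\tau)/s\}$, and let $A_\tau$ be the form $A_V$ of Step 2 for $e=e_\tau$.

The matrix with rows $\lambda_0,\dots,\lambda_{d-1}$ is inverted by replacing $w$ with $-w$. Using this, \eqref{E:taylor} and $d_\tau\ell\ge\tau+s$, we get
$$A_\tau\preceq4^{\tau+s-\sigma}\sum_{j<e_\tau}4^{-j\ell}P^{[j]}(\xi)^2\le B_{\xi,\ell+s,t}.$$
The last inequality holds because $j<e_\tau$ means $j\ell\le\tau$ and $\tau+s\le t-js$.

Put $R_\tau=\frac12\sum_{\tau'<\tau}A_{\tau'}$. Since $A_{\tau'}\le B_{\tau'+s}\le4^{\tau'+s-\tau}B_\tau$, we have $R_\tau\le B_\tau$. So Lemma \ref{L:gauss}(iv) and \eqref{E:rank} give
$$f(R_\tau)-f(R_{\tau+s})\ge f(B_\tau)-f(B_\tau+\tfrac12A_\tau)\ge f(B_\tau)-f(B_\tau+A_\tau)-\tO(1).$$
The form $R_t$ has rank at most $k$, and $R_t\preceq B_{\xi,\ell+s,t}$. Summing over the $\tO(N^{1/3})$ values of $\tau$ and using \eqref{E:rank}, \eqref{E:share} and \eqref{E:move}, we obtain
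$$F(\xi,\ell+s,t)\le F(\xi,\ell,0)-\sum_\tau\frac{e_\tau}{d_\tau}\big(F(\xi,\ell,\tau)-F(\xi,\ell,\tau+s)\big)+\tO(N^{1/3}).$$
The ratios $e_\tau/d_\tau$ are non-increasing, and equal $1$ for $\tau\le t-ks$. So there is a random variable $\mathbf t\in\{0,s,\dots,t\}$ such that $\mathbf t>\tau$ has probability $e_\tau/d_\tau$, and $\mathbf t\ge t-ks$. The last inequality reads
\begin{equation}\label{E:step}
F(\xi,\ell+s,t)\le\EE F(\xi,\ell,\mathbf t)+\tO(N^{1/3}).
\end{equation}
As $v(\ell,\tau+s)-v(\ell,\tau)=sd_\tau$, we also have the exact identity
\begin{equation}\label{E:mart}
\EE v(\ell,\mathbf t)=s\sum_\tau e_\tau=s\,\#\{(j,\tau):j\ell\le\tau\le t-(j+1)s\}=v(\ell+s,t).
\end{equation}

\medskip
\textbf{Step 4: iteration.} Now let $\ell,\ell',t,t'$ be as in the proposition, put $v_0=v(\ell,t)$, and let
$$\varphi(y)=\tfrac12\Big(v_0-y+\sqrt{(v_0-y)^2+N^{5/3}}\Big).$$
Then $0\le\varphi(y)-(v_0-y)_+\le N^{5/6}$ and $0\le\varphi''\le N^{-5/6}$. Let $E_i$ be the maximum of $F(\xi,is,\tau)-\varphi(v(is,\tau))$ over the multiples $\tau$ of $s$ in $[0,N\log N]$.

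Changing either argument of $v$ by at most $s$ changes $v$ by at most $k^2s$. Hence \eqref{E:lip} and monotonicity give $E_{\lfloor\ell/s\rfloor}\le F(\xi,\ell,t)+\tO(N^{2/3})$. By \eqref{E:step}, \eqref{E:mart} and Taylor's formula,
$$E_{i+1}\le E_i+(k^2s)^2N^{-5/6}+\tO(N^{1/3})=E_i+\tO(N^{1/2}).$$
After $\tO(N^{1/3})$ steps we reach $E_{\lceil\ell'/s\rceil}\le F(\xi,\ell,t)+\tO(N^{5/6})$. The proposition follows, because $F(\xi,\ell',t')\le F(\xi,s\lceil\ell'/s\rceil,s\lfloor t'/s\rfloor)$. \qed

\medskip
For the rest of this section, $\xi$ satisfies the conclusion of Proposition \ref{P:transfer}.

\subsection{The case $\sigma\le(\log n)^3$}
We use the principle that a power series with bounded integer coefficients cannot have a zero of high multiplicity at a given non-zero point of the unit disc (cf.\ \cite{BBBP}). Write $F_m$ for $F$ in degree $m$, with the same $\sigma$. For $n/\sigma^4\le m\le n$ put
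$$L=\log\frac1\xi,\qquad\kappa=\Big\lceil\frac{(1+\eta)\sigma}L\Big\rceil,\qquad\ell_m=\frac{2(1+3\eta)m\sigma}{\kappa(\kappa+1)}.$$
Then $v(\ell_m,\kappa\ell_m)=(1+3\eta)m\sigma$, and $\ell_m\asymp m/\sigma$. In particular $\ell_m\ge\sqrt n$, and the scales used below are in the range of Proposition \ref{P:transfer}.

Let $m<m'\le\min\{n,(1+\eta)m\}$, and put $\ell=\ell_m$ and $t=\kappa\ell+(m'-m)L$. We first show that
\begin{equation}\label{E:strip}
F_{m'}(\xi,\ell,t)\le F_m(\xi,\ell,\kappa\ell)+(m'-m)\sigma^{-3}+\kappa.
\end{equation}
For $0\le i\le m'-m$ consider the form $q_i(G)=(Q_0+B_{\xi,\ell,t})(z^iG)$ on polynomials $G$ of degree at most $m'-i$. The coefficients of the power series $(\xi+2^{-\ell}w)^{-i}$ have absolute sum $(\xi-2^{-\ell})^{-i}\le2^{1+iL}$. Multiplying by this series, we see that
\begin{equation}\label{E:qi}
q_i\ge Q_0+\tfrac14B_{\xi,\ell,\kappa\ell}.
\end{equation}

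Let $G\in\cP_{m'-i}$ be random, with the Gaussian weights of $q_i$. By \eqref{E:qi} and Lemma \ref{L:gauss}(ii), each coefficient of $G$ has expected modulus at most $2^\sigma$, and $\EE|G^{[j]}(\xi)|\le2^{\sigma+1-\ell}$ for $j<\kappa$. So the Taylor polynomial $G_0$ of $G$ at $\xi$, of degree less than $\kappa$, satisfies $\EE\max_{|z|\le1}|G_0|\le2^{\kappa+\sigma+1-\ell}\le2^{-\sigma}$. With $\rho=1-1/\sigma$ we also have $\EE\max_{|z|=\rho}|G|\le\sigma2^\sigma$. Since $G-G_0$ vanishes to order $\kappa$ at $\xi$, the Schwarz lemma gives
$$|G(0)-G_0(0)|\le(\xi/\rho)^\kappa\max_{|z|=\rho}|G-G_0|.$$
Hence $\EE|G(0)|=O(\sigma2^{-\eta\sigma})$. But $G(0)$ is an integer, and it vanishes with probability $\theta(q_{i+1})/\theta(q_i)$. Thus $\log\theta(q_i)\le\log\theta(q_{i+1})+\sigma^{-3}$ for $i<m'-m$. By \eqref{E:qi} and Lemma \ref{L:gauss}(i), $\log\theta(q_{m'-m})\le F_m(\xi,\ell,\kappa\ell)+\kappa$. This proves \eqref{E:strip}.

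The definition of $\ell_m$ gives $t/\ell\le(1+\eta/2)\kappa$, so
$$v(\ell,t)-v(\ell,\kappa\ell)\le(m'-m)L\,(t/\ell+1)\le(1+3\eta)(m'-m)\sigma.$$
In other words, $v(\ell,t)\le v(\ell_{m'},\kappa\ell_{m'})$. Proposition \ref{P:transfer} in degree $m'$ and \eqref{E:strip} now yield
$$F_{m'}(\xi,\ell_{m'},\kappa\ell_{m'})\le F_m(\xi,\ell_m,\kappa\ell_m)+(m'-m)\sigma^{-3}+2N^{0.9}.$$
Start from $m=\lceil n/\sigma^4\rceil$ and the trivial bound $F_m\le(m+1)(\sigma+1)$. In $O(\log\sigma)$ steps we reach $F_n(\xi,\ell_n,\kappa\ell_n)=O(n/\sigma^3)=o(\ell_*)$. As $\ell_n\le\ell_*$ and $N^{0.9}=o(\ell_*)$, one more application of Proposition \ref{P:transfer} proves part (i) of Lemma \ref{L:count}.

For part (ii), note that Jensen's formula gives
\begin{equation}\label{E:jensen}
\log|P|_{\xi,\ell}\ge\sum_{P(\alpha)=0}\log\max\{|\xi-\alpha|,2^{-\ell}\}
\end{equation}
for every non-zero $P\in\cP_n$ and every $\ell$, where roots are counted with multiplicity. Suppose $H(P)\le2^\sigma$. Dividing by a power of $z$ and applying Jensen's formula at the origin, we see that $P$ has $O(\sigma)$ non-zero roots in $|z|\le1-\delta$. All other roots are at distance at least $\delta$ from $\xi$. So $\log|P|_{\xi,\ell_*}\ge-O(\sigma\ell_*+n)=-o(N)$.

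\subsection{The case $\sigma>(\log n)^3$}
Here we use discriminants. Let $\mu(G)$ be the logarithm of the Mahler measure of $G$. For $x\in J$ put
$$u_x(\alpha)=\Big(\log\frac\delta{2|x-\alpha|}\Big)_+,\qquad W_x(G,\ell)=\sum_{G(\alpha)=0}\min\{\ell,u_x(\alpha)\}.$$
If $|x-x'|\le2^{-\ell}$, then $W_{x'}(G,\ell)=W_x(G,\ell)+O(\deg G)$.

We need a local version of Mahler's inequality \cite{M1}. If $G\in\ZZ[z]$ has degree $q$ and simple roots $\alpha_i$, then $W=W_x(G,\ell)$ satisfies
\begin{equation}\label{E:disc}
W(W-\ell)/\ell\le2q\mu(G)+q\log(q/\delta).
\end{equation}
To prove this, put $u_i=u_x(\alpha_i)$ and consider the Vandermonde matrix of the roots. The Gram matrix of the rows with $u_i>0$ is dominated by the Cauchy matrix $\big(1/(1-\alpha_i\bar\alpha_j)\big)$, whose determinant is $\prod_{i\ne j}|\alpha_i-\alpha_j|\big/\prod_{i,j}|1-\alpha_i\bar\alpha_j|$. For these roots, $|1-\alpha_i\bar\alpha_j|\ge\delta$ and $|\alpha_i-\alpha_j|\le\delta2^{-\min\{u_i,u_j\}}$. Estimating the other rows by their lengths, we get
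$$0\le\log|\operatorname{disc}G|\le2q\mu(G)+q\log(q/\delta)-\sum_{i\ne j}\min\{u_i,u_j\}.$$
Since $\min\{u_i,u_j\}\ge\min\{\ell,u_i\}\min\{\ell,u_j\}/\ell$, inequality \eqref{E:disc} follows.

For integers $d\ge1$ and $m\ge\sqrt{\sigma_0}$, let $\mathcal G(d,m)$ be the set of non-constant irreducible $G\in\ZZ[z]$ with positive leading coefficient, $\deg G\le d$ and $\mu(G)\le m$. Put $\Delta=d(m+\log(d/\delta))$ and $h=\lceil\Delta^2\rceil$. Call $G\in\mathcal G(d,m)$ {\sl heavy\/} for a cell $I$ of level $\ell\le h$ if
$$W_{x_I}(G,\ell)\ge\sqrt{2\ell\Delta}+1.$$
Fewer than $h$ polynomials are heavy for $I$, since a product of $h$ of them would have $W(W-\ell)/\ell>2h^2\Delta$, contrary to \eqref{E:disc}. Attach to $I$ the intervals of length $\Delta^{-10}|I|$ centred at the real parts of their roots. The cost is at most $hd\Delta^{-10\gamma}\le\Delta^{-4}$. As $\Delta\ge dm$, the union over all $(d,m)$ is a small scheme by \eqref{E:small}.

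Assume that $\xi$ is not removed by it. We claim that, for all $G\in\mathcal G(d,m)$ and $\ell>0$,
\begin{equation}\label{E:irr}
W_\xi(G,\ell)\le\sqrt{2\ell\Delta}+O(d\log\Delta)\qquad\text{and}\qquad W_\xi(G,\ell)=O(\Delta).
\end{equation}
Follow the cells containing $\xi$. Let $\ell_1$ be the first level at which $G$ is heavy, or $\ell_1=h$ if there is none. For $\ell\le\ell_1$ we have $W_\xi(G,\ell)\le\sqrt{2\ell\Delta}+O(d)$. If $G$ is heavy at level $\ell_1$, all its roots have $u_\xi(\alpha)\le\ell_1+O(\log\Delta)$, because $\xi$ is not removed. If $G$ is never heavy, then $W_\xi(G,h)<h$, so all roots have $u_\xi(\alpha)<h$. Either way the first bound holds for all $\ell$, and $u=\max_\alpha u_\xi(\alpha)$ is finite. The second bound follows from the first one at $\ell=u$, since $u\le W_\xi(G,u)=\max_\ell W_\xi(G,\ell)$ and $d\log\Delta=O(\Delta)$.

Now let $0\ne P\in\cP_n$ with $\|P\|\le\nu2^\sigma$. Let $G_i$ be its non-constant irreducible factors, listed with multiplicity, of degrees $d_i$. Since $\log n<\sigma^{1/3}$, we have $\sum\mu(G_i)\le\log\|P\|\le(1+o(1))\sigma$. Apply \eqref{E:irr} with $d=d_i$ and $m=\lceil\max\{\mu(G_i),\sqrt\sigma\}\rceil$. The factors with $\mu(G_i)\le\sqrt\sigma$ contribute $O(n\sqrt\sigma)=o(N)$ to $W_\xi(P,\ell_*)$. For the others, $\Delta=(1+o(1))d_i\mu(G_i)$. By the Cauchy--Schwarz inequality, $W_\xi(P,\ell_*)\le\sqrt{2\ell_*N}+o(N)$. With \eqref{E:jensen} this gives
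\begin{equation}\label{E:low}
\log|P|_{\xi,\ell_*}\ge-W_\xi(P,\ell_*)-O(n)\ge-\big(\sqrt2\,\eta+o(1)\big)N,
\end{equation}
which proves part (ii).

For part (i), take $t=(\sqrt2\,\eta+2\eta^2)N$, so that $v(\ell_*,t)\le t^2/(2\ell_*)+t\le(1+5\eta)N$. If $(Q_0+B_{\xi,\ell_*,t})(P)\le n+1$, then $\|P\|\le\nu2^\sigma$, and $|P|_{\xi,\ell_*}=O(\nu2^{\sigma-t})$ by Taylor's formula and \eqref{E:cauchy}. Since $\sigma\le\eta^2N$, this contradicts \eqref{E:low} unless $P=0$. By Lemma \ref{L:gauss}(iii), $F(\xi,\ell_*,t)\le1$, and Proposition \ref{P:transfer} gives (i). This completes the proof of Lemma \ref{L:count}. \qed

\section{Proof of Lemma \ref{L:excl}}\label{S:5}

Fix $n\ge n_0$ and $\sigma\ge\sigma_0$, and put $\sigma^+=\lceil(1+2\eta)\sigma\rceil$, $\ell^+=\ell_*(n,\sigma^+)$ and $\lambda=2^{\eta N-a_0}$. For a cell $I$ of level $j+2$ with $\ell^+<j\le2N$, let
$$\cP(I)=\{P\in\cP_n:H(P)\le2^{(1+\eta)\sigma},\ |P|_{x_I,j+1}\le\lambda\}.$$
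If $\#\cP(I)\le2^{\eta j/20}$, attach to $I$ the intervals of radius $2^{-j-\eta j/7}$ centred at the real parts of the roots of the non-zero members of $\cP(I)$. Since $\log N=o(\ell^+)$, the cost is at most $N^{-4}$. By \eqref{E:small} the union over all $n,\sigma$ is a small scheme. Let $\xi$ be removed neither by it nor by the scheme of Lemma \ref{L:count}.

Suppose that $P$ violates part (i). Put $\ell=a_0+\sigma-T$. Since $2\ell\ge a_0+\sigma$, Taylor's formula gives $|P|_{\xi,\ell}=O(\nu2^{-a_0})$, which is less than $\lambda$. On the other hand $|P|_{\xi,\ell^+}>\lambda$, by Lemma \ref{L:count}(ii) for $(n,\sigma^+)$. So the least integer $j$ with $|P|_{\xi,j}\le\lambda$ satisfies $\ell^+<j\le\ell+1$. If $I\ni\xi$ is a cell of level $j+2$, then $P\in\cP(I)$. We will show that $\xi$ is removed through $I$.

First we bound $\#\cP(I)$, using the forms and the function $F$ that belong to $(n,\sigma^+)$. Let $t=a_0+\sigma-\eta N$. Every $G\in\cP(I)$ has $|G|_{\xi,j+2}\le\lambda$, so $B_{\xi,j+2,t}(G)\le1$ by Parseval's identity. Also $Q_0(G)\le(n+1)4^{-\eta\sigma}=o(\ell^+)$. Moreover,
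$$v(j+2,t)\ge2t-\ell-3\ge N+T/100-2\eta N-3\ge(1+5\eta)n\sigma^+.$$
Lemma \ref{L:gauss}(iii) and Lemma \ref{L:count}(i) give $\log\#\cP(I)=o(\ell^+)$, so $\#\cP(I)\le2^{\eta j/20}$.

Next we bound the distance $\rho$ from $\xi$ to the nearest root of $P$, assuming as we may that $\rho>0$. By the minimality of $j$ there is $z_0$ with $|z_0-\xi|\le2^{1-j}$ and $|P(z_0)|>\lambda\ge2^{-N}$. As $|P|\le2^N$ on the disc $|z-z_0|\le\delta/2$, Jensen's formula shows that $P$ has at most $5N/j$ roots within distance $2^{-j/2}$ of $\xi$. Factoring $P$, we find
$$\frac{2^{\eta N}}\nu\le\frac{|P(z_0)|}{|P(\xi)|}\le\Big(1+\frac{2^{1-j}}\rho\Big)^{5N/j}\big(1+2^{1-j/2}\big)^n.$$
The last factor is at most $2$. Hence $1+2^{1-j}/\rho\ge2^{\eta j/6}$, and so $\rho\le2^{-j-\eta j/7}$. Thus $\xi$ is removed, a contradiction. This proves (i).

If $\sigma>(\log n)^3$, every point of $K(\xi;a_0,T,\sigma)$ has height $O(\nu2^\sigma)\le2^{(1+\eta)\sigma}$, so (ii) follows from (i). If $\sigma\le(\log n)^3$, then $\ell_*\le n$. In that case (ii) follows from \eqref{E:ZF} and Lemma \ref{L:count}(i), because $a_0+T+\sigma\ge(1+5\eta)N$. \qed

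\section{Proofs of Theorems \ref{T:win} and \ref{T:ae}}\label{S:6}

We have $\Omega_{-\xi}(n,H)=\Omega_\xi(n,H)$ and $\Omega_{1/\xi}(n,H)=|\xi|^{-n}\Omega_\xi(n,H)$. On a compact interval not containing $0$, the map $\xi\mapsto1/\xi$ extends to a bi-Lipschitz homeomorphism of $\RR$. So for both theorems it is enough to work in an arbitrary interval $J$ as in \S\ref{S:2}.

\begin{proof}[Proof of Theorem \ref{T:win}]
By Theorem \ref{T:BNY} the set $S'=S\cap\bigcap_{n<n_0}\cB_n$ is absolute winning. Combine the small scheme of Theorem \ref{T:local} with the schemes $\cU_{n,\sigma_0}$, $n\ge n_0$. The total cost is $o(1)$. By Lemma \ref{L:cantor}, the points of $S'\cap J$ that are not removed form a set of dimension $1-o(1)$. Each such point $\xi$ satisfies $\Omega_\xi(n,H)\ge(4^{\sigma_0}H)^{-n}$ for all $n\ge n_0$ and all $H$. It also lies in $\cB_n$ for every $n<n_0$, so $\xi\in\cE$. Letting $\sigma_0\to\infty$ gives $\dim(\cE\cap S\cap J)=1$.
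\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ae}]
Discard from $J$ the set $X$ of Theorem \ref{T:local}. For all $n\ge n_0$ and $r\ge\sigma_0$, also discard the points removed by $\cU_{n,r}$ through cells of level at most $2^{nr/600}$. The discarded set has measure at most $o(1)+\sum_{n,r}2^{-nr/600}=o(1)$.

Let $\xi$ be a remaining point. Given $n\ge n_0$ and $H$, take $r=\sigma_0+\lceil1200\,n^{-1}\log\log4H\rceil$. Then
$$2n(r+\lceil\log H\rceil)\le2nr\log4H\le2^{nr/600},$$
so Theorem \ref{T:local} gives
$$\Omega_\xi(n,H)\ge(4^rH)^{-n}\ge(4^{\sigma_0+1}H)^{-n}(\log4H)^{-2400}.$$
For $n<n_0$, Bernik's theorem \cite{Ber} gives $\Omega_\xi(n,H)\ge c(\xi)H^{-n}(\log4H)^{-2}$ for almost all $\xi$. It remains to let $\sigma_0\to\infty$.
\end{proof}

\section{Consequences and questions}\label{S:7}

Let $\xi\in\cE$. The mean value inequality, applied to minimal polynomials, gives a constant $C'=C'(\xi)$ such that
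$$|\xi-\alpha|\ge\big(C'H(\alpha)\big)^{-\deg\alpha-1}$$
for every algebraic number $\alpha$, where $H(\alpha)$ is the height of its minimal polynomial over $\ZZ$. Thus $\xi$ is badly approximable by algebraic numbers of all degrees with a single constant.

Mahler's order function \cite{M2} of a transcendental number $\xi$ is the maximum $O(u\,|\,\xi)$ of $-\log|P(\xi)|$ over non-zero $P=\sum c_jz^j\in\ZZ[z]$ with $2^{\deg P}\sum|c_j|\le u$. Taking $n=\lfloor\frac12\log u\rfloor$ and $H=\lfloor\sqrt u/(n+1)\rfloor$ in \eqref{E:box} shows that $\liminf O(u\,|\,\xi)/(\log u)^2\ge1/4$ for every real transcendental $\xi$, with logarithms to base $2$. By Theorems \ref{T:main} and \ref{T:ae}, this ratio tends to $1/4$ for all $\xi\in\cE$ and for almost all real $\xi$.

We do not know whether $\cE$ is absolute winning. The proof of Theorem \ref{T:local} needs the exponent $\gamma$ to be close to $1$, whereas the winning property corresponds to arbitrarily small $\gamma$. It would also be interesting to replace the exponent $2400$ in Theorem \ref{T:ae} by $1+\varepsilon$, as in Bernik's theorem for a fixed degree.

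\end{document}
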